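\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\vskip 0.2cm\noindent{\bf Step #1}\ }
\newcommand{\claim}{\vskip 0.1cm\noindent{\bf Claim}\ }

\begin{document}

\title[Positively Curved Steady Ricci Solitons]{On the Critical Points and Asymptotic Cones of Positively Curved Steady Ricci Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{steady gradient Ricci soliton, positive curvature operator, critical point, asymptotic cone}

\begin{abstract}
We show that every pointed polyhedral cone in $\R^{n-1}$ whose facets are all tangent to one ball is the asymptotic cone of a complete $n$-dimensional steady gradient Ricci soliton with positive curvature operator. Consequently, in every dimension $n\ge4$ there are such solitons whose potential has no critical point, and they admit no finite-dimensional classification.
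\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}
A steady gradient Ricci soliton is a complete Riemannian manifold $(M^n,g)$ with a function $f$ such that $\Ric+\nabla^2f=0$. On a steady soliton $\nabla R=2\Ric(\nabla f)$, and $R+|\nabla f|^2$ is constant.
\end{definition}

Z.-H. Zhang \cite{Z} proved that $\nabla f$ is complete on every complete gradient soliton, so that the soliton generates a self-similar Ricci flow. The next question about this vector field is whether it has a zero. It always has one on a shrinking soliton \cite{CZ}, and on an expanding soliton with $\Ric\ge0$. On a steady soliton with $\Ric>0$, it has a zero exactly when $R$ attains its maximum. Attainment of the maximum is the hypothesis in Hamilton's theorem on eternal solutions \cite{H2}, and it is assumed in much of the work on positively curved steady solitons (see \cite{CH,Cao}). Lai \cite{L2} proved that it is automatic in dimension three. To our knowledge the question has remained open for $n\ge4$, even for positive curvature operator.

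A related question is how many such solitons there are. Lai \cite{L1} constructed the flying wings as limits of collapsing expanding solitons, and showed in \cite{L3} that every planar sector of angle less than $\pi$ is the asymptotic cone of a three-dimensional one. Her method has produced K\"ahler examples \cite{CCL} and an $(n-2)$-parameter family in dimension $n$ \cite{CLL}. In these constructions the limit is taken at the critical point of the potential, so the resulting solitons have one.

We answer both questions by prescribing the asymptotic cone.

\begin{definition}
Let $\nu_1,\dots,\nu_m$ be distinct unit vectors spanning $\R^k$, $k\ge2$. The cone $C=\{x:\nu_j\cdot x\ge0\text{ for all }j\}$ is called circumscribed if there is a vector $e$ with $\nu_j\cdot e=1$ for all $j$. We call $e$ its axis.
\end{definition}

Thus every facet of $C$ touches the unit ball centred at $e$. Every simplicial cone is circumscribed. Our main result is the following.

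\begin{theorem}\label{main}
Let $n\ge3$ and let $C\subset\R^{n-1}$ be a circumscribed cone with axis $e$. There is an $O(2)$-invariant steady gradient Ricci soliton $(M^n,g,f)$, with $R+|\nabla f|^2=|e|^2$, such that:

(i) the curvature operator is positive, and $M$ is diffeomorphic to $\R^n$;

(ii) for $q\in M$, as $s\to\infty$, the spaces $(M,s^{-1}d,q)$ converge to $(C,0)$ and the functions $s^{-1}f$ converge to $-e\cdot x$;

(iii) $f$ has a critical point if and only if $e\cdot x>0$ on $C\setminus\{0\}$. If $e\cdot x<0$ for some $x\in C$, then $\inf_M|\nabla f|>0$.
\end{theorem}

For $n\ge4$, take $\nu_j=(\sigma_j,1)/\sqrt2$, where the points $\sigma_j\in S^{n-3}$ affinely span $\R^{n-2}$ and have first coordinate at least $\frac12$. Then $e=(0,\dots,0,\sqrt2)$. The point $x=(1,0,\dots,0,-\frac12)$ lies in $C$, and $e\cdot x<0$. Since the number of points $\sigma_j$ is arbitrary, we obtain:

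\begin{corollary}\label{cor}
For every $n\ge4$ there are steady gradient Ricci solitons on $\R^n$ with positive curvature operator and $\inf|\nabla f|>0$. In particular neither $f$ nor $R$ has a critical point. Their asymptotic cones include families depending on arbitrarily many parameters.
\end{corollary}

By \cite{L2} the restriction $n\ge4$ is sharp. For $n=3$, Theorem \ref{main} recovers the result of \cite{L3}. We do not address uniqueness, or cones that are not polyhedral.

The soliton looks like $C\times S^1$, closed off by a cigar along each facet. All the cigars have the same width, so all facets recede at the same speed, and the cone is translated by $e$. This picture comes from the work of Bourni, Langford and Tinaglia \cite{BLT} on mean curvature flow. As in \cite{L1}, we take a limit of Deruelle's expanding solitons \cite{D}. However, we determine their whole large-scale shape, and we take the limit at a corner of that shape, which may be far from the critical point. The main analytic tool is Perelman's estimate for the distance function, whose soliton form underlies \cite{Z}.

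\section{Expanding Ricci Solitons}

Put $k=n-1$ and $\Box=\partial_t-\Delta$. Let $P=\{x\in\R^k:\nu_j\cdot x\ge0\}$ be a polyhedral cone with unit normals $\nu_j$, which has interior points and contains no line. Set $\ell(x)=\min_j\nu_j\cdot x$; on $P$ this is the distance to $\partial P$. For small $\eps>0$ consider the convex cone
$$\{(x,y)\in\R^k\times\R^2:|y|\le\eps\ell(x)\},$$
on which $O(2)$ acts through $y$. We approximate it, to within $\eps^3$ in the unit ball, by an $O(2)$-invariant convex cone whose boundary has a smooth link with positive second fundamental form in the sphere. To do so, mollify the gauge function of a cross-section and add a small multiple of the squared norm. For fixed $\eps$, the link can be made to depend continuously, in $C^\infty$, on normals $\nu_j$ ranging over a compact set.

Denote the boundary of the new cone by $\mathcal C(P,\eps)$. By the Gauss equation, its link has curvature operator greater than $1$. We use the following result in the form in which it is applied in \cite[Section 2]{L1}; see also \cite{FLS} for the uniqueness.

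\begin{theorem}[Deruelle \cite{D}]\label{der}
Let $\mathcal C$ be the cone over a smooth metric on $S^{n-1}$ with curvature operator greater than $1$. There is a unique expanding gradient Ricci soliton with nonnegative curvature operator asymptotic to $\mathcal C$. The isometries of $\mathcal C$ extend to it, and it depends continuously on the link.
\end{theorem}

We regard the soliton as a Ricci flow $g(t)$, $t>0$, on a manifold $M$ identified with $\mathcal C(P,\eps)$. As $t\to0$, the metric converges to the cone metric, smoothly away from the vertex $p$, and $d_t$ increases to the cone distance $d_0$. The negative $u$ of the potential can be taken $O(2)$-invariant and normalized so that
\begin{equation}\label{sol}
\begin{gathered}
\nabla^2u=\Ric+\frac g{2t},\qquad R+|\nabla u|^2=\frac ut,\\
\partial_t(tu)=tR,\qquad \partial_t(tR)=2t\Ric(\nabla u,\nabla u)\ge0 .
\end{gathered}
\end{equation}
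The function $u$ has its minimum at $p$, the value $u(p)$ does not depend on $t$, and $\max R(\cdot,t)=u(p)/t$. The first two equations give
$$d_t(p,\cdot)\le2\sqrt{tu}\le d_t(p,\cdot)+2\sqrt{tu(p)}.$$
Hence $4tu\to d_0(p,\cdot)^2$ as $t\to0$.

The hypersurface $\{y_2=0\}$ is fixed by a reflection, so it is totally geodesic and orthogonal to the orbits. Its half $Y=\{y_2=0,\ y_1\ge0\}$ is isometric to $M/O(2)$, and has the totally geodesic boundary $Z=\{y=0\}$. Distances in $Y$ agree with those in $M$. We have $g=g_Y+\psi^2d\theta^2$, with $\psi=0$ and $|\nabla\psi|=1$ on $Z$. The sectional curvature of $\partial_\theta$ and a unit vector $v\in TY$ is $-\nabla^2\psi(v,v)/\psi$. Thus $\psi$ is concave on $Y$ and nonincreasing in $t$, and
\begin{equation}\label{heat}
\Box\log\psi=0\quad\text{on }M\setminus Z .
\end{equation}
A geodesic of $Y$ starting at $a$ can be continued for length $d_t(a,Z)$, and $\psi\ge0$ is concave along it. Therefore
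\begin{equation}\label{conc}
\begin{aligned}
&\psi(z,t)\ge(1-\lambda)\psi(a,t)\quad\text{if }d_t(a,z)\le\lambda\,d_t(a,Z),\ \lambda<1,\\
&\psi\le2\psi(a,t)\quad\text{on a shortest geodesic from $Z$ to $a$.}
\end{aligned}
\end{equation}

Every $a\in Y$ has a time-independent coordinate $x(a)\in\R^k$. At time zero, $Y$ is the graph of the concave function $\psi(\cdot,0)$ over a convex cone which is $\eps^3$-close to $P$, and $Z$ is the boundary of that cone. So
\begin{equation}\label{init}
\begin{aligned}
\psi(a,0)&=\eps\ell(x(a))+O(\eps^3|x(a)|),\\
d_0(a,b)&=|x(a)-x(b)|+O(\eps|x(a)|+\eps|x(b)|).
\end{aligned}
\end{equation}

We recall \cite[Lemma 8.3]{P}; compare \cite[Proposition 2.2]{Z}. If $\Ric\le r^{-2}$ on $B_t(a,r)$, then
\begin{equation}\label{per1}
\Box\, d_t(a,\cdot)\ge-n/r\quad\text{outside }B_t(a,r)
\end{equation}
in the barrier sense. If also $\Ric\le r^{-2}$ on $B_t(b,r)$, then every shortest geodesic $\gamma$ from $a$ to $b$ satisfies
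\begin{equation}\label{per2}
\int_\gamma\Ric(\dot\gamma,\dot\gamma)\le 2n/r,\qquad\text{and so}\quad -\partial_td_t(a,b)\le2n/r .
\end{equation}
In particular, if $R(\cdot,T)\le\Lambda$, then $R(\cdot,t)\le\Lambda T/t$, and
\begin{equation}\label{dist}
0\le d_0-d_T\le4n\sqrt\Lambda\,T .
\end{equation}

\begin{definition}
Let $\eps_i\to0$. Let $P_i$ be cones whose normals converge to those of a cone $P_\infty$ with interior points and no lines, and let $M_i$ be the flow coming out of $\mathcal C(P_i,\eps_i)$. Times $T_i\to\infty$ are called admissible if $R(\cdot,T_i)\le\Lambda$ for a constant $\Lambda$, and $\eps_iT_i\to\mu\in(0,\infty]$.

From now on we omit the index $i$ and pass to subsequences freely. In limits, $\ell$ refers to $P_\infty$. Geometric quantities are taken at time $T$ unless another time is shown. Sequences of points $a\in Y$ are always assumed to satisfy $d(p,a)=O(T)$. Such a sequence is called \emph{flat} if $d(a,Z)\to\infty$ and $R(a)\to0$.
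\end{definition}

Since $u$ is proper and strictly convex, the argument of Gromoll and Meyer \cite{GM} bounds the injectivity radius below by $\pi/\sqrt\Lambda$. Also $|\nabla u|(a)$ is bounded by \eqref{sol}. By Shi's estimates, $(M,g,u-u(a),a)$ therefore subconverges smoothly to a steady soliton with $\nabla^2u=\Ric$ and bounded nonnegative curvature operator. We call it the \emph{local limit} at $a$. If $R(a)\to0$, the local limit is flat by the strong maximum principle.

The first proposition says that little has happened at a flat point since time zero.

\begin{proposition}\label{flat}
Let $a$ and $b$ be flat sequences.

(i) Along shortest geodesics from $a$ to $b$ we have $\int\Ric(\dot\gamma,\dot\gamma)\to0$. Moreover,
$$d(a,b)=|x(a)-x(b)|+o(T),\qquad u(a)=\frac{|x(a)|^2}{4T}+o(T).$$

(ii) If $\psi(a,T)$ is bounded, then $\psi(a,0)/\psi(a,T)\to1$, and $d_0(a,Z)\ge cT$ for some constant $c>0$.
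\end{proposition}

\begin{proof}
(i) Choose $r\to\infty$ so slowly that $R\le r^{-2}$ on $B_T(a,r)\cup B_T(b,r)$ and $r^2=o(d(a,Z))$. Put $r_t=r\sqrt{t/T}$. Since $tR$ increases and distances decrease with time, $R(\cdot,t)\le r_t^{-2}$ on $B_t(a,r_t)\cup B_t(b,r_t)$. Also
\begin{equation}\label{rt}
\int_t^T\frac{d\tau}{r_\tau}\le\frac{2(T-t)}r .
\end{equation}
The first two assertions now follow from \eqref{per2} and \eqref{init}. The third follows from
$$4Tu(a,T)=d_0(p,a)^2+\int_0^T4tR(a,t)\,dt$$
and $tR(a,t)\le T/r^2$.

(ii) Suppose $\psi(a,T)\le\rho$. Let $[t_*,T]\subset[0,T]$ be the largest interval on which $\psi(a,t)\le2\psi(a,T)$, and put $L(t)=d_t(a,Z)\ge L(T)$. For $t\in(t_*,T]$, consider $\psi$ along a shortest geodesic from $Z$ to $a$. We have $\psi\le4\rho$ by \eqref{conc}. Also $\psi'(0)=1$, and $\psi'(L)\le2\rho/L\le\frac12$ by concavity. Hence
$$\int\Ric(\dot\gamma,\dot\gamma)\ge\int\frac{-\psi''}{\psi}\ge\frac1{8\rho}=:c ,$$
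and consequently
\begin{equation}\label{L}
L(t)\ge L(T)+c(T-t)\qquad\text{on }[t_*,T].
\end{equation}

Take a smooth function $\chi$ which is constant and at most $3r$ on $[0,r]$, and satisfies $\chi(s)\ge s$, $0\le\chi'\le1$ and $\chi''\le1/r$. Define
$$\Phi(z,t)=r^2+(n+3)\int_t^T\frac{d\tau}{r_\tau}-\chi(d_t(a,z)).$$
By \eqref{per1}, $\Box\Phi\le-2/r$, and $|\nabla\Phi|\le1$. So $\Box e^{-\Phi/r}>0$ in the barrier sense.

Fix $t_1\in(t_*,T)$, and let $\mathcal U$ be the compact set $\{\Phi\ge0,\ t_1\le t\le T\}$. By \eqref{rt} and \eqref{L}, we have $d_t(a,z)=o(L(t))$ on $\mathcal U$, uniformly in $t$ and $t_1$. Thus $\mathcal U$ misses $Z$, and by \eqref{conc}
$$\log\psi(z,t)\ge\log\psi(a,t)-o(1)\quad\text{on }\mathcal U .$$
By \eqref{heat}, the function $\log\psi+e^{-\Phi/r}$ attains its minimum over $\mathcal U$ where $\Phi=0$ or $t=t_1$. Since $\Phi(a,T)\ge r^2-3r$, this gives
$$\log\psi(a,T)+o(1)\ge\min\{\log\psi(a,T)+1,\ \log\psi(a,t_1)\}.$$
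Hence $\psi(a,t_1)\le(1+o(1))\psi(a,T)$, uniformly in $t_1$. This forces $t_*=0$ for large $i$, and both assertions follow.
\end{proof}

Let $q\in Y$, and let $s\to\infty$ with $s=O(T)$. A pointed Gromov--Hausdorff limit $\Omega$ of $(Y,d/s,q)$ will be called a \emph{limit at scale $s$}. It is an Alexandrov space of nonnegative curvature. We use \cite{BGP} for the basic properties of such spaces. The next proposition gives the speed of the boundary of $\Omega$.

\begin{proposition}\label{front}
Let $\Omega$ be a limit at scale $s$.

(i) $\Omega$ has dimension $k$. Every sequence converging to a regular point of $\Omega$ is flat.

(ii) Suppose that $\Omega$ is identified with a convex subset of $\R^k$, and that $(u-u(q))/s$ converges to the restriction of a $C^1$ function $U$. Then every $z\in\partial\Omega$ is a limit of points of $Z$. If $\Omega$ has a unique inner unit normal $\nu$ at $z$, then there is a flat sequence $a\to z$ such that, with $\xi=\lim x(a)/T$,
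$$\nu\cdot\nabla U(z)=\frac2{\mu\ell(\xi)}\quad\text{if }\mu<\infty,\qquad\quad\nu\cdot\nabla U(z)=0\quad\text{if }\mu=\infty .$$
\end{proposition}

\begin{proof}
(i) By \eqref{init} and \eqref{dist}, a limit at scale $T$ has asymptotic cone $P_\infty$, so it has dimension $k$. By the Bishop--Gromov inequality, limits at smaller scales are noncollapsed too.

Let $a$ converge to a regular point. That point has $(k,\delta)$-strainers for every $\delta>0$. Lift them to $Y$, and join them to $a$ by shortest geodesics. By Toponogov's theorem, letting $i\to\infty$ and then $\delta\to0$, we obtain $k$ orthogonal lines in the local limit at $a$. So the local limit splits off $\R^k$ and is flat. These lines lie in the limit of $(Y,a)$, which is therefore $\R^k$. It has no boundary, so $d(a,Z)\to\infty$.

(ii) Boundary points with a unique normal are dense in $\partial\Omega$, so we may assume $z$ is one. If $z$ were not a limit of points of $Z$, a neighbourhood of $z$ would lie in a noncollapsed limit of the smooth manifolds $\{y_2=0\}$. Such a limit cannot have a half-space as a tangent cone \cite[Section 6]{CC}. So there are points $z_i\in Z$ converging to $z$.

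Choose $\tau_0>0$ with $z+\tau_0\nu$ in the interior of $\Omega$, and a sequence $b\to z+\tau_0\nu$. It is flat by (i). Let $\gamma$ be a shortest unit speed geodesic from $z_i$ to $b$. The tangent cone at $z$ is a half-space. So the argument of (i) gives $k-1$ orthogonal lines through the base point of the local limit at $z_i$, all orthogonal to the limit of $\gamma$. These lines stay in the limit of $Y$, and hence lie in its boundary.

The local limit is therefore $\R^{k-1}\times S$, where $S$ is a surface of revolution $d\sigma^2+\psi(\sigma)^2d\theta^2$, and $\gamma$ converges to a radial ray of $S$. On $S$ the soliton equation reads
$$u''=u'\psi'/\psi=-\psi''/\psi\ge0.$$
With $\psi(0)=0$ and $\psi'(0)=1$, it gives $u'=2\psi/\rho^2$ and $\psi'=1-\psi^2/\rho^2$ for some $\rho\in(0,\infty]$. So $S$ is a cigar or the plane. Along the ray, $\psi\to\rho$, $u'\to2/\rho$ and $R\to0$.

Choose $D\to\infty$ so slowly that $D=o(s)$, the sequence $a=\gamma(D)$ is flat, $\psi(a,T)\to\rho$, and $(u\circ\gamma)'(D)\to2/\rho$. By \eqref{sol} and Proposition \ref{flat}(i), between $a$ and $b$ we have
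$$(u\circ\gamma)'(\tau s)=\frac2\rho+\frac{\tau s}{2T}+o(1).$$
Integrating and passing to the limit gives $\nu\cdot\nabla U(z)=2/\rho$.

It remains to identify $\rho$. By \eqref{init}, $\psi(a,0)=\eps T(\ell(\xi)+o(1))$. If $\rho<\infty$, Proposition \ref{flat}(ii) shows that $\ell(\xi)>0$ and $\psi(a,0)\to\rho$. Then $\mu<\infty$ and $\rho=\mu\ell(\xi)$. If $\rho=\infty$, then $\psi(a,0)\ge\psi(a,T)\to\infty$, so $\mu=\infty$.
\end{proof}

\section{Steady Ricci Solitons}

We now prove Theorem \ref{main}, in four steps. We write $P^*$ for the dual of a cone $P$. A boundary point of a convex set will be called smooth if it has a unique normal. A closed convex set with interior points is the intersection of its supporting half-spaces at smooth points.

\begin{proof}[Proof of Theorem \ref{main}]
\step{1} We first find the shape of the expanding solitons at scale $T$. Here $P_\infty$ need not be circumscribed.

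\claim\emph{The times $T=1/\eps$ are admissible. For these times $(Y,d/T)$ converges to $K=\{\xi\in\R^k:\ell(\xi)\ge2\}$, and $u/T$ converges to $|\xi|^2/4$. A flat sequence $a$ converges to $\lim x(a)/T$. Any sequence with $x(a)/T\to\xi\in K$ converges to $\xi$.}

\vskip 0.1cm
Start with any admissible times, and let $\Omega$ be a limit at scale $T$. Choose flat sequences converging to a countable dense set of regular points of $\Omega$. By Proposition \ref{flat}(i), the limits of $x/T$ along these sequences define an isometry of $\Omega$ onto a closed convex set $K\subset P_\infty$. Under this identification, every flat sequence $a$ converges to $\lim x(a)/T$, and $u/T\to|\xi|^2/4$.

Every point of $K$ is the limit of a flat sequence. Since $d_T\le d_0$, the last assertion of the Claim follows. By \eqref{dist}, every point of $P_\infty$ is within bounded distance of $K$. So $P_\infty$ is the recession cone of $K$.

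Suppose $\mu<\infty$, and put $\kappa=2/\sqrt\mu$. At a smooth point $\xi\in\partial K$ with normal $\nu$, Proposition \ref{front} gives
$$(\nu\cdot\xi)\,\ell(\xi)=\kappa^2 .$$
Since $\nu\in P_\infty^*$ and $\xi-\ell(\xi)\nu\in P_\infty$, we have $\nu\cdot\xi\ge\ell(\xi)$. Hence $\ell(\xi)\le\kappa\le\nu\cdot\xi$.

The first inequality shows that the convex set $\{\ell>\kappa\}$ misses $\partial K$. This set meets $K$, so it is contained in $K$. The second shows that $\nu\cdot x\ge\kappa$ on $K$ for every $\nu$ in the closure of the set of normals at smooth points. This compact set generates $P_\infty^*$, so it contains the normal of every facet of $P_\infty$. Thus $K=\{\ell\ge\kappa\}$. For $\mu=1$ this is the set in the Claim.

It remains to prove that $T=1/\eps$ is admissible, that is, that $\eps u(p)$ is bounded. For this we take instead $T=u(p)$, so that $\max R(\cdot,T)=1$. Fix $x_0$ in the interior of $P_\infty$. By \eqref{dist}, for a large constant $A$ the point $a$ with $x(a)=A(1+T)x_0$ satisfies $d(a,Z)\ge1$. On a shortest geodesic from $Z$ to $a$ we have $\psi'(0)=1$ and $-\psi/2\le\psi''\le0$, so $\psi(1)\ge\frac12$. By \eqref{conc}, $\psi(a,0)\ge\psi(a,T)\ge\frac14$. Hence $\eps(1+T)$ is bounded away from zero, and these times are admissible.

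If $\mu=\infty$ for these times, Proposition \ref{front} gives $\nu\cdot\xi=0$ at all smooth points of $\partial K$. Then $0\in K$. But $\min_K|\xi|^2/4=\lim u(p)/T=1$, a contradiction. This proves the Claim.

\step{2} From now on $T=1/\eps$. In this step $P_\infty=C$, so that $K=V+C$ with $V=2e$. We describe $Y$ near $V$ at all scales between $1$ and $T$.

For $w$ in the interior of $C$, let $o_w\in Y$ be the point with $x(o_w)=T(V+w)$. It converges to the interior point $V+w$ of $K$, so it is flat. Fix affinely independent $w_0,\dots,w_k$ in the interior of $C$. There is an affine map $\mathcal L:\R^{k+1}\to\R^k$ with $\mathcal L(|x-w_0|^2,\dots,|x-w_k|^2)=x$ for all $x$. Define
$$X=T\,\mathcal L\big(T^{-2}d(o_{w_0},\cdot)^2,\dots,T^{-2}d(o_{w_k},\cdot)^2\big):Y\to\R^k .$$
This map is uniformly Lipschitz on $B(p,AT)$ for each $A$, and $X/T$ converges to $\xi-V$ on $K$.

\claim\emph{Suppose that $q$ converges to $V$ at scale $T$, and that $s\to\infty$ with $s=o(T)$. Then $(X-X(q))/s$ identifies every limit at scale $s$ based at $q$ with a polyhedron}
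\begin{equation}\label{poly}
\Omega=\{x:\nu_j\cdot x\ge-h_j\text{ for all }j\},\qquad h_j\in[0,\infty].
\end{equation}
\emph{Moreover, $(u-u(q))/s$ converges to $e\cdot x$.}

\vskip 0.1cm
Let $a$ be a flat sequence converging to $V$ at scale $T$. We let $w$ range over a countable dense subset of the interior of $C$, containing the particular vectors used below, and write $\hat w=w/|w|$. Let $\omega_w\in T_aY$ be the initial unit vector of a shortest geodesic from $a$ to $o_w$.

By \eqref{sol}, $|\nabla u(a)|^2\to|V|^2/4=|e|^2$. Integrating $\nabla^2u$ along the geodesic and using Proposition \ref{flat}(i), we get
$$\tfrac14\big(|V+w|^2-|V|^2\big)=|w|\langle\nabla u(a),\omega_w\rangle+\tfrac14|w|^2+o(1).$$
So $\langle\nabla u(a),\omega_w\rangle\to e\cdot\hat w$. Identify $T_aY$ isometrically with $\R^k$ so that $\nabla u(a)\to e$, and pass to the limit. Together with Toponogov's theorem, this gives
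\begin{equation}\label{ang}
\omega_w\cdot e=\hat w\cdot e,\qquad\omega_w\cdot\omega_{w'}\le\hat w\cdot\hat w' .
\end{equation}

Let $e_1,\dots,e_{k-1}$ be an orthonormal basis of $e^\perp$. Take $\alpha>0$ so small that the vectors $w_l^\pm=\cos\alpha\,\hat e\pm\sin\alpha\,e_l$ lie in the interior of $C$. By \eqref{ang},
$$\omega_{w_l^\pm}=\cos\alpha\,\hat e+\sin\alpha\,\eta_l^\pm$$
for unit vectors $\eta_l^\pm\perp e$ with $\eta_l^-=-\eta_l^+$, and the $\eta_l^+$ are orthonormal. After an orthogonal transformation fixing $e$, we may assume $\omega_{w_l^\pm}=w_l^\pm$. For general $w$, the two inequalities $\omega_w\cdot w_l^\pm\le\hat w\cdot w_l^\pm$ add up to an equality. Thus both are equalities, and $\omega_w=\hat w$ for all $w$.

Now let $b\ne a$ be a second such sequence, with $T_bY$ identified with $\R^k$ in the same way. Put $D=d(a,b)=o(T)$. Let $\zeta$ and $\zeta'$ be the limits of the unit vectors at $a$ and at $b$ pointing into a shortest geodesic between them. By Toponogov's theorem,
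\begin{equation}\label{hinge}
2D\,\zeta'\cdot w-o(D)\le\frac{d(o_w,b)^2-d(o_w,a)^2}{T}\le-2D\,\zeta\cdot w+o(D).
\end{equation}
So $(\zeta+\zeta')\cdot w\le0$ on $C$. On the other hand, by \eqref{sol} and Proposition \ref{flat}(i),
$$u(b)-u(a)=D\,\zeta\cdot e+o(D)=-D\,\zeta'\cdot e+o(D).$$
Hence $(\zeta+\zeta')\cdot e=0$. As $e$ is an interior point of $C$, it follows that $\zeta'=-\zeta$. The two bounds in \eqref{hinge} therefore agree. By the definition of $X$,
$$X(b)-X(a)=D\zeta+o(D).$$

Limits of flat sequences are dense in $\Omega$. So $(X-X(q))/s$ converges to an isometry of $\Omega$ onto a closed convex subset of $\R^k$ containing $0$, and $(u-u(q))/s\to e\cdot x$. In the same way, $(d(o_w,\cdot)-d(o_w,q))/s\to-\hat w\cdot x$. Shortest geodesics towards $o_w$ thus converge to rays with direction $\hat w$, and $\Omega+C\subset\Omega$.

Let $\nu$ be the normal at a smooth point of $\partial\Omega$. Then $\nu\in C^*$, so $\nu=\sum c_j\nu_j$ with $c_j\ge0$. Proposition \ref{front}, with $\mu=1$ and $\xi=V$, gives
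$$\sum c_j=\nu\cdot e=2/\ell(V)=1.$$
A convex combination of distinct unit vectors is a unit vector only if it is one of them. So $\nu$ is one of the $\nu_j$, which proves \eqref{poly}.

\step{3} We now choose the cones $P_i$ and the base points so that all $h_j$ vanish.

\claim\emph{There are cones $P_i\to C$, points $q\in Y$ converging to $V$ at scale $T$, and numbers $\delta=\delta_i\to0$ with $\delta T\to\infty$, such that $h_1=\dots=h_m=0$ in every limit based at $q$ at a scale $s\le\delta T$.}

\vskip 0.1cm
By the last paragraph of Step 2, no $\nu_j$ is a nonnegative combination of the others. So there are vectors $v_j$ with $\nu_j\cdot v_j=-1$ and $\nu_l\cdot v_j\ge0$ for $l\ne j$. Put $c=\min_j1/|v_j|$. The polyhedron \eqref{poly} contains $\tau v_j$ for $0\le\tau\le h_j$. Hence the $h_j$ are determined by $\Omega$, and
\begin{equation}\label{vis}
\min\{h_j,c\lambda\}\le\max\{-\nu_j\cdot x:x\in\Omega,\ |x|\le\lambda\}\le h_j\qquad(\lambda>0).
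\end{equation}

Fix $\bar\nu$ in the interior of $C^*$ and outside the span of any $k-1$ of the $\nu_j$. Suppose that $\bar\nu\cdot x\ge0$ on $\Omega$. By Farkas' lemma, $\bar\nu$ is then a positive combination of $k$ independent vectors $\nu_j$ with $h_j=0$. In particular,
\begin{equation}\label{span}
\begin{gathered}
\{\nu_j:h_j=0\}\text{ spans }\R^k,\\
\text{and $0$ is the only minimum point of $\bar\nu\cdot x$ on $\Omega$.}
\end{gathered}
\end{equation}

Let $\Sigma=\{\beta\in\R^m:\beta_j\ge0,\ \sum\beta_j=1\}$. For small $\delta>0$ and $\beta\in\Sigma$, tilt $\nu_j$ slightly in the plane spanned by $\nu_j$ and $e$, to a unit vector $\nu_j'$ with $\nu_j'\cdot V=2-\delta\beta_j$. Let $C(\delta\beta)$ be the cone with these normals. Let $K(\delta\beta)$ be the set which Step 1 associates with it. As $\delta\to0$,
$$\frac{K(\delta\beta)-V}{\delta}=\{x:\nu'_j\cdot x\ge\beta_j\}\longrightarrow Q_\beta:=\{x:\nu_j\cdot x\ge\beta_j\}.$$

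Fix $\eps_i\to0$. Consider the flows coming out of $\mathcal C(C(\delta\beta),\eps_i)$, with $X$ defined as in Step 2. Let $W\subset Y$ be the closed ball about $p$ of radius $(2|V|+1)T$. For fixed small $\delta$, Step 1 shows that $X/T$ is an $o(1)$-Gromov--Hausdorff approximation from $(W,d/T)$ to the corresponding ball of $K(\delta\beta)-V$. This is uniform in $\beta$, because Step 1 allows the cones to vary with $i$. Choose $\delta=\delta_i\to0$ so slowly that $\delta T\to\infty$ and these errors are $o(\delta)$, uniformly in $\beta$.

Call $q\in W$ a \emph{tip} if it minimizes $\bar\nu\cdot X$ on $W$. For any sequence of parameters $\beta_i$, tips converge to $V$ at scale $T$. So Step 2 applies at tips, and all the limits $\Omega$ satisfy \eqref{span}. If $\beta_i\to\beta$, then $X(q)/(\delta T)$ subconverges to a point $x_\beta\in Q_\beta$. The limit at scale $\delta T$ is $Q_\beta-x_\beta$, so at that scale
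\begin{equation}\label{top}
h_j=\nu_j\cdot x_\beta-\beta_j .
\end{equation}

For a tip $q$, define
$$H_j(q,s)=s^{-1}\max\{\nu_j\cdot(X(q)-X(a)):a\in Y,\ d(q,a)\le s\}.$$
There is a constant $D$ such that the following hold for all $i\ge D$, all $\beta\in\Sigma$, all tips $q,q'$ and all $s\in[D,\delta T]$:

(a) if $H_j(q,s)\le c/2$, then $H_j(q,2s)\le c/2$;

(b) the vectors $\nu_j$ with $H_j(q,s)\le c/4$ span $\R^k$;

(c) $|H_j(q,s)-H_j(q',s)|\le c/4$.

\noindent Indeed, otherwise one of these fails along a sequence with $i,s\to\infty$, and we pass to a limit at scale $s$. In case (a), \eqref{vis} gives $h_j\le c/2$, and then $\limsup H_j(q,2s)\le c/4$, a contradiction. Case (b) contradicts \eqref{span}. In case (c), $d(q,q')/s$ is bounded away from zero. Then the limit at scale $d(q,q')$ has two minimum points of $\bar\nu\cdot x$, again contradicting \eqref{span}.

Suppose $H_j(q,D)\le c/2$ along a sequence. By (a), $H_j(q,2^ND)\le c/2$ whenever $2^ND\le\delta T$. In a limit at a scale $s\le\delta T$, \eqref{vis} then gives $h_j\le c\lambda/2$ for every $\lambda\in(0,1)$. Thus
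\begin{equation}\label{pers}
H_j(q,D)\le c/2\ \Longrightarrow\ h_j=0\text{ at every scale }s\le\delta T .
\end{equation}
If $m=k$, the Claim already follows from (b), for any choice of $\beta$.

In general, define for each $i$
$$A_j=\{\beta\in\Sigma:H_j(q,D)\le c/4\text{ for some tip }q\}.$$
By Theorem \ref{der}, the space $Y$ with its marked points $p,o_{w_0},\dots,o_{w_k}$ depends continuously on $\beta$. So the sets $A_j$ are closed. We show that for large $i$ and every nonempty $J\subset\{1,\dots,m\}$, each $\beta\in\Sigma$ supported in $J$ lies in $\bigcup_{j\in J}A_j$.

If not, there are a fixed $J$ and counterexamples $\beta_i\to\beta$. By (b), there are tips $q$ and a fixed index set $I$ such that $\{\nu_j\}_{j\in I}$ spans $\R^k$ and $H_j(q,D)\le c/4$ for $j\in I$. Then $I\cap J=\emptyset$. By \eqref{pers} and \eqref{top}, $\nu_j\cdot x_\beta=\beta_j=0$ for $j\in I$. Hence $x_\beta=0$. But $0\notin Q_\beta$, since some $\beta_j$ is positive.

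The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} now gives $\beta_i\in\bigcap_jA_j$. Take $P_i=C(\delta_i\beta_i)$ and any tip $q$. By (c), $H_j(q,D)\le c/2$ for all $j$. The Claim follows from \eqref{pers}.

\step{4} We take the local limit at the points $q$ of Step 3.

The distance $d(q,Z)$ is bounded. Otherwise the limit at scale $\min\{d(q,Z),\delta T\}$ would be $C$, and its boundary point $0$ would not be a limit of points of $Z$. This contradicts Proposition \ref{front}. So the $O(2)$-actions converge, and the local limit $(M_\infty,g,u)$ is a warped product over the limit $Y_\infty$ of $Y$, with the circle collapsing along $\partial Y_\infty$. With $f=-u$, it is a steady gradient soliton with nonnegative curvature operator. By \eqref{sol}, $R+|\nabla f|^2=\lim u(q)/T=|e|^2$.

By \eqref{init} and \eqref{dist}, $\psi$ is bounded on $M_\infty$. So $M_\infty$ and $Y_\infty$ have the same asymptotic cone. By a diagonal argument, every blow-down of $(Y_\infty,u)$ is a limit at some scale $s\le\delta T$. By Steps 2 and 3, it is $(C,e\cdot x)$. This proves (ii).

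To prove (i), note that the double of $Y_\infty$ has nonnegative curvature and Euclidean volume growth, so its soul is a point. Hence $Y_\infty$, a retract of its double, is simply connected. So is $M_\infty$.

Consider the de Rham decomposition of $M_\infty$. There is no Euclidean factor, since $C$ contains no line. The fixed set of $SO(2)$ has codimension two, so $SO(2)$ acts nontrivially on exactly one factor. Any other factor would be a factor of $Y_\infty$. It would then be a nonflat steady soliton with bounded nonnegative curvature operator and Euclidean volume growth, which is impossible by \cite[Proposition 11.4]{P}. So $M_\infty$ is irreducible.

It is not Einstein, being noncompact and nonflat with nonnegative curvature. By Berger's theorem, its holonomy group is $SO(n)$ or $U(n/2)$. In the second case, a reflection in $O(2)$ would be holomorphic or antiholomorphic. This is impossible for $n\ge3$, because it fixes a hypersurface. So the holonomy group is $SO(n)$. By Hamilton's strong maximum principle \cite{H1}, the image of the curvature operator is parallel, and hence equals the holonomy algebra. Thus the curvature operator is positive, and $M_\infty$ is diffeomorphic to $\R^n$ by \cite{GM}.

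Finally, $u$ is strictly convex. If it has a critical point, it grows at least linearly, so $e\cdot x>0$ on $C\setminus\{0\}$ by (ii). Conversely, if $e\cdot x>0$ on $C\setminus\{0\}$, then $u$ tends to $+\infty$ at infinity and has a minimum. For any $a\in M_\infty$, convexity gives $u\ge u(a)-|\nabla u(a)|\,d(a,\cdot)$. Blowing down, we obtain $|\nabla u(a)|\ge-e\cdot x$ for every unit vector $x\in C$. This proves (iii), and completes the proof.
\end{proof}

\end{document}
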